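# Translational tiling of the plane is undecidable for three polyominoes, and for two tiles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that it is undecidable whether three simply connected polyominoes tile the plane by translations, even when two of them are fixed. We also prove that it is undecidable whether two finite, not necessarily connected, subsets of $\mathbb Z^2$ tile $\mathbb Z^2$ by translations, even when one of them is a fixed set of six squares. In the second result the number of tiles is optimal.

## 1. Introduction

A *tile* is a finite nonempty subset of $\mathbb Z^2$, whose elements we regard as unit squares. A *polyomino* is an edge-connected tile. A set of tiles *tiles the plane* if $\mathbb Z^2$ is a disjoint union of translates of its members. Allowing real translations changes nothing, as one sees by restricting a tiling of $\mathbb R^2$ to a generic coset of $\mathbb Z^2$.

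### Previous results

For polyominoes, Ollinger [8] proved undecidability with 11 tiles. This was lowered in several steps to 7 by Yang and Zhang [10], to 5 by Kim [6], and to 4 by Stade [9, Theorem 3 and Table 1]. The November 2026 version of [9] lists the cases of two and three tiles as open.

When tiles may be disconnected, Yang and Zhang [11] reached 4 tiles. The MIT–ULB CompGeom Group [7] reached 3, one of them disconnected. For one tile the problem is decidable, by Bhattacharya [2]. Demaine and Langerman [4] recently proved undecidability for one tile in $\mathbb Z^3$. In their table of all dimensions and numbers of tiles, the only open entry is two tiles in $\mathbb Z^2$ [4, Table 1].

### New results

**Theorem 1.** There are fixed simply connected polyominoes $F_2$ and $F_3$, with 40 and 60 squares, such that the following problem is co-RE-complete, and hence undecidable: given a simply connected polyomino $B$, does $\{F_2,F_3,B\}$ tile the plane by translations?

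**Theorem 2.** Let $T=\{0,1,2,5,6,7\}$. The following problem is co-RE-complete, and hence undecidable: given a tile $C\subset\mathbb Z^2$, does $\{T\times\{0\},\,C\}$ tile the plane by translations?

Theorem 1 improves the bounds of Kim and Stade in their own setting. Theorem 2 settles the open entry of [4] and is optimal by [2]. We do not settle the case of two *connected* tiles.

Both families contain sets that tile the plane but have no doubly periodic tiling. Otherwise one could decide the problem by searching in parallel for a periodic tiling and for a finite obstruction.

### Method and credit

Wang tiles are encoded in small horizontal displacements of the copies of one large tile. The small tiles fill the gaps that these displacements open, although they cannot tile the plane alone.

Filling unused dents with a small tile goes back to Ollinger's tooth [8] and the staple of Demaine and Langerman [3]. Our keys and locks are a variant of Kim's [6]. Stade [9] also stores information in the offsets of large blocks, and constrains them through gap pieces with two states. Here the same small tiles serve as both teeth and gap pieces.

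The only external result needed is Berger's theorem [1]: it is co-RE-complete to decide whether a finite nonempty set $W$ of Wang tiles tiles the plane. By compactness, $W$ tiles the plane if it tiles a quadrant. Compactness also puts both of our problems in co-RE, so it suffices to give reductions.

## 2. Encoding Wang tiles by differences

Write $e_1=(1,0)$, $e_2=(0,1)$, and $\tau(p)=(p_1+p_2)\bmod 2\in\{0,1\}$.

**Lemma 3.** From $W$ one can compute a multiple $\mu\ge 600$ of $6$, and sets $D_{i,\tau}\subset 3\mathbb Z\cap[-\mu,\mu]$ for $i\in\{1,2\}$ and $\tau\in\{0,1\}$, with the following properties. Consider the conditions
$$s(p+e_i)-s(p)\in D_{i,\tau(p)}\qquad(i=1,2),\tag{1}$$
$$s(p+e_1)-s(p+e_2)\equiv\tau(p)\pmod 2.\tag{2}$$

- (a) If $W$ tiles the plane, some $s:\mathbb Z^2\to3\mathbb Z\cap[0,\mu]$ satisfies (1) and (2) for all $p$.
- (b) If some $s:\mathbb N^2\to\mathbb Z$ satisfies (1) and (2) for all $p\in\mathbb N^2$, then $W$ tiles the plane.

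*Proof.* Let $\Sigma=W\times\{0,1\}^2$. For $\alpha\in\Sigma$, let $q(\alpha)=(q_1,q_2)$ be its second component, with addition modulo 2. Call $\tau(q(\alpha))$ the *type* of $\alpha$. Number the symbols by $j(\alpha)\in\{1,\dots,|\Sigma|\}$, and put
$$\sigma(\alpha)=3\,(10^{j(\alpha)}+q_1q_2),\qquad \mu=6\cdot10^{|\Sigma|}.$$
A sum of at most four values of $\sigma$ determines the multiset of symbols involved: divide by 3 and read the decimal digits.

Call $(\alpha,\beta)$ an *$i$-pair* if $q(\beta)=q(\alpha)+e_i$ and the Wang tile of $\beta$ may follow that of $\alpha$ in direction $e_i$. Let $D_{i,\tau}$ consist of the numbers $\sigma(\beta)-\sigma(\alpha)$, over all $i$-pairs with $\alpha$ of type $\tau$.

(a) Given a Wang tiling $w$, put $s(p)=\sigma(w(p),\,p\bmod 2)$. Then (1) holds. Since $s(p)\equiv p_1p_2\pmod2$, so does (2).

(b) By (1), each edge $(p,p+e_i)$ is labelled by a unique $i$-pair. Consider the unit square at $p$. Let the labels along $p,\ p+e_1,\ p+e_1+e_2$ be $(\alpha,\beta)$ and $(\beta',\delta)$. Let those along $p,\ p+e_2,\ p+e_1+e_2$ be $(\alpha',\gamma)$ and $(\gamma',\delta')$. The two paths have the same total increment. Separating the symbols by type gives the multiset identities
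$$\{\delta,\alpha'\}=\{\delta',\alpha\},\qquad \{\beta,\gamma'\}=\{\gamma,\beta'\}.$$

Suppose $\beta=\gamma$. Then $q(\alpha')=q(\alpha)+(1,1)$. Writing $q(\alpha)=(q_1,q_2)$, we get
$$s(p+e_1)-s(p+e_2)=\sigma(\alpha')-\sigma(\alpha)\equiv(q_1+1)(q_2+1)-q_1q_2\equiv\tau(p)+1,$$
contrary to (2). So $\beta=\beta'$ and $\gamma=\gamma'$. Then $q(\delta)=q(\alpha)+(1,1)$, so $\delta\neq\alpha$. Hence $\alpha=\alpha'$ and $\delta=\delta'$.

Thus all edges at a vertex assign it the same symbol. These symbols give a Wang tiling of the quadrant. ∎

For Theorem 2 we replace the parity condition by more directions. Let $V=\{-2,\dots,2\}^2\setminus\{0\}$.

**Lemma 4.** From $W$ one can compute a positive multiple $\nu$ of $180$, and sets $E_u\subset180\mathbb Z\cap[-\nu,\nu]$ for $u\in V$, such that $W$ tiles the plane if and only if some $s:\mathbb Z^2\to\mathbb Z$ satisfies
$$s(p+u)-s(p)\in E_u\qquad(p\in\mathbb Z^2,\ u\in V).\tag{3}$$
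In that case $s$ can be chosen with values in $180\mathbb Z\cap[0,\nu]$.

*Proof.* Now let $\Sigma=W\times(\mathbb Z/5)^2$, with $\sigma(\alpha)=18\cdot10^{j(\alpha)}$ and $\nu=18\cdot10^{|\Sigma|}$. Let $E_u$ consist of the numbers $\sigma(\beta)-\sigma(\alpha)$ with $q(\beta)-q(\alpha)\equiv u\pmod 5$. For $u=e_1,e_2$ we also require the Wang tiles to match in direction $u$. A Wang tiling $w$ gives the solution $s(p)=\sigma(w(p),\,p\bmod5)$.

Conversely, let $s$ satisfy (3). Each ordered pair $(p,p')$ with $p'-p\in V$ has a unique label $(\alpha,\beta)$, with $\alpha\ne\beta$. The reversed pair has label $(\beta,\alpha)$.

Call two points *neighbours* if their $\ell^\infty$ distance is 1. Let $(\alpha,\beta)$ and $(\alpha',\beta')$ be the labels from $p$ to distinct neighbours $p'$ and $p''$. Let $(\gamma,\delta)$ be the label of $(p',p'')$. Then
$$\{\beta',\alpha,\gamma\}=\{\alpha',\beta,\delta\}$$
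as multisets. This forces exactly one of $\alpha=\alpha'$ and $\beta=\beta'$.

So the eight labels from $p$ to its neighbours agree pairwise in exactly one coordinate. It follows that they all agree in the same coordinate. Call $p$ *positive* if this is the first coordinate.

Suppose $p$ is positive and $p,p',p''$ are mutual neighbours, with labels $(\alpha,\beta)$ and $(\alpha,\beta')$ from $p$. The labels from $p'$ to $p$ and $p''$ are then $(\beta,\alpha)$ and $(\beta,\beta')$, so $p'$ is positive. Hence all points are positive or none is. In the latter case, replace $s(p)$ by $-s(-p)$, which satisfies (3) and makes all points positive.

Let $\alpha(p)$ be the common first coordinate at $p$. The label of $(p,p+e_i)$ is $(\alpha(p),\alpha(p+e_i))$, so we obtain a Wang tiling. ∎

## 3. Three polyominoes

Fix $\mu$ and $D_{i,\tau}$ from Lemma 3. We construct $B$ so that keys and locks enforce (1), while the need to fill one narrow gap enforces (2).

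### 3.1 Bricks and fillers

Let
$$U=\big((\{0,\dots,9\}\times\{0,1\})\setminus\{(2,0)\}\big)\cup\{(7,2)\},\qquad v=(0,3).$$
Call $(7,2)$ the *spike* of $U$, and the missing square $(2,0)$ its *notch*. The two *fillers* are
$$F_2=U\cup(U+v),\qquad F_3=U\cup(U+v)\cup(U+2v).$$

```
                        .......#..
                        ##########
                        ##.#######
     .......#..         .......#..
U =  ##########   F2 =  ##########
     ##.#######         ##.#######
```

The *bricks* $[x,y]=U+(10x+5y,\,2y)$, for $x,y\in\mathbb Z$, partition $\mathbb Z^2$. We call $x$ the *position* and $y$ the *course* of the brick. Its *level* is $3y+r$, where $r\in\{-1,0,1\}$ and $r\equiv x\pmod 3$. Thus each level consists of every third brick of one course.

Note that $v$ does not carry bricks to bricks. Except for multiples of $v$, translations in this section are written in the brick coordinates $(x,y)$.

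Put
$$M=100\mu,\qquad A=99M,\qquad \langle X,Y\rangle=(AX,\,33Y).$$
Translation by $\langle X,Y\rangle$ adds $99Y$ to all levels and preserves the parity of positions.

### 3.2 The large tile

Define
$$\omega(k)=A\quad\text{for }|k|\le1,\qquad \omega(k)=(99-|k|)M\quad\text{for }2\le|k|\le97.$$
The *lens* centred at the origin is the union of the bricks $[x,y]$ whose level $k$ satisfies
$$|k|\le97\quad\text{and}\quad|x|\le\omega(k)-10\mu.$$
It is a very flat stepped diamond occupying courses $-32$ to $32$.

**The core** consists of four lenses, centred at
$$a=\langle0,2\rangle,\quad b=\langle0,0\rangle,\quad c=\langle2,0\rangle,\quad d=\langle2,-2\rangle,$$
together with three connectors:

- a *bridge*, made of the bricks of course 0 between the lenses $b$ and $c$;
- two *necks*, at $\langle0,1\rangle$ and $\langle2,-1\rangle$, each made of the bricks in the course of that point and within $\mu$ positions of it.

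```
a
|
b---c
    |
    d
```

**Pockets.** An upward *pocket* of depth $r$, whose *mouth* is the brick $z$, is the union of the *pieces* $z+v,\dots,z+rv$. A downward pocket has pieces $z-v,\dots,z-rv$. The mouth is not part of the pocket. A pocket of depth 2 can be filled by $F_2$, or it can be filled together with its mouth by $F_3$.

We remove the following pockets from the core. Coordinates and levels are relative to the centre of the lens concerned. Every pocket points towards the middle course of its lens.

1. *Step pockets*, of depth 2, in all four lenses. The mouths are the bricks of level $k$ with $50\le|k|\le97$ and
$$\omega(k)-10\mu<|x|\le\omega(k)+20\mu.$$
2. *Pole pockets*, of depth 2, in all four lenses. The mouths are the bricks $[x,\pm33]$ with $|x|\le20\mu$ that are not in a neck and have the following parity. In course $-33$, $x$ is even. In course $33$, $x$ is odd for $b,c,d$ and even for $a$.
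3. *Locks*, of depth 4, in lens $c$ for $\tau=0$ and in lens $b$ for $\tau=1$. The mouths are
$$[-A/2-t,\,-17]\quad(t\in D_{1,\tau}),\qquad[-A/2-t,\,17]\quad(t\in D_{2,\tau}).$$

**Keys.** Let $z_1$ be the brick $[A/2,16]$ of lens $c$, and let $z_2$ be the brick $[A/2,-16]$ of lens $d$. We add *key 1*, with pieces $z_1+v,\dots,z_1+4v$, and *key 2*, with pieces $z_2-v,\dots,z_2-4v$.

The resulting tile is $B$. It is computable from $W$.

**Geometry of the pockets.** The definitions give the following facts.

- Every mouth lies outside the core.
- In the ten courses following a mouth in the direction of its pocket, all bricks within 20 positions of the mouth belong to the lens. Indeed, the half-width of the lens there is at least $\omega(k)+90\mu$ for a step pocket, $190\mu$ for a pole pocket, and $A/2+40\mu$ for a lock.
- Two pockets of one lens with the same direction have mouths either in the same course and at least 2 positions apart, or more than $\mu$ positions apart.
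- No pocket reaches the courses $|y|\le6$ of its lens.

So each pocket lies in its own vertical shaft, ten squares wide, with intact walls. In particular:

> **(S)** The squares immediately to the left and right of the $10\times2$ rectangle of each pocket piece belong to $B$. The translate $z\pm(r+1)v$ just beyond the end of a pocket is contained in $B$.

In a lens, the bricks of a given position form an interval of courses containing the middle course. The connectors join the lenses in a path. Hence the core is connected and has no holes.

Removing a pocket leaves horizontal ledges in its shaft. Each ledge is attached to a wall, and each remaining notch square is attached to the square below it. The pocket itself is joined to the outside through its mouth. Each key is attached to the core along one edge. Therefore $B$ is a simply connected polyomino.

### 3.3 From a Wang tiling to a tiling by $F_2,F_3,B$

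Take $s$ from Lemma 3(a). For $p\in\mathbb Z^2$, let $B_p$ be the translate of $B$ by
$$\big\langle\,2(p_1+p_2)-\tau(p),\ p_1-3p_2\,\big\rangle+(s(p),0).\tag{4}$$

**The coarse arrangement.** First ignore the shifts $s(p)$. Put $\psi(X,Y)=X+2Y\bmod 8$, and let
$$\Gamma=\{(X,Y)\in(2\mathbb Z)^2:\ \psi(X,Y)=0\}.$$
This lattice is generated by $(4,-2)$ and $(0,4)$. The copies with $\tau(p)=0$ sit at the points of $\Gamma$, and those with $\tau(p)=1$ at the points of $\Gamma+(1,1)$.

The centres $b,c,a,d$ have $\psi=0,2,4,6$. So exactly one lens is centred at each $\langle X,Y\rangle$ with $X+Y$ even.

Call $\langle X,Y\rangle$ a *gate* if $X+Y$ is odd. A gate has a lens above, below, to the left and to the right of it. Modulo $\Gamma$ there are eight gates, distinguished by $\psi$:

| $\psi$ | occupied by |
|---|---|
| $1$ | the bridge of a copy with $\tau=0$ |
| $0,\ 2$ | the necks of a copy with $\tau=0$ |
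| $4$ | the bridge of a copy with $\tau=1$ |
| $3,\ 5$ | the necks of a copy with $\tau=1$ |
| $6,\ 7$ | nothing (*open* gates) |

There is one open gate for each $p$.

- If $\tau(p)=0$, it lies at $\langle3,-2\rangle$ relative to $B_p$. Lens $d$ of $B_{p+e_1}$ is above it, and lens $c$ of $B_{p+e_2}$ is below it.
- If $\tau(p)=1$, it lies at $\langle3,0\rangle$ relative to $B_p$. Lens $b$ of $B_{p+e_1}$ is above it, and lens $a$ of $B_{p+e_2}$ is below it.

**The gaps.** At each level $k$, the intervals $|x-AX|\le\omega(k-99Y)$ of the lenses meeting that level abut and cover the line. This follows from $\omega(k)=A$ for $|k|\le 1$, and from $\omega(k)+\omega(k-99)=A$ for $2\le k\le97$.

The actual lenses are shorter by $10\mu$ at each end. The shifts $s(p)\in3\mathbb Z\cap[0,\mu]$ preserve levels. Hence the shifted cores are disjoint. Every brick outside them, which we call a *gap brick*, is within $11\mu$ positions of a point where two of the intervals at its level meet.

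We claim that every gap brick is the mouth of a pocket of depth 2. There are three cases, since a bridge leaves no gap bricks at its gate.

- *The meeting point is not a gate.* The two lenses meeting there have relative levels $k$ and $k-99$, with $2\le k\le97$. One of these has absolute value at least 50, and that lens has a step pocket at the gap brick.
- *It is a gate with a neck.* Relative to the copy containing the neck, the lens above has pole pockets at the even positions. The lens below, which is $b$ or $d$, has them at the odd positions.
- *It is the open gate of $p$.* The lens above has mouths at the positions $x\equiv s(p+e_1)\pmod 2$. The lens below has them at $x\equiv s(p+e_2)+1-\tau(p)\pmod 2$. By (2), these parities are opposite.

**Filling.** Cover each gap brick, together with one such pocket, by a copy of $F_3$. Fill all other pockets of depth 2 with $F_2$.

By (4), the displacements from $B_p$ to $B_{p+e_1}$ and to $B_{p+e_2}$ are
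$$\langle1+2\tau(p),1\rangle+(t_1,0)\quad\text{and}\quad\langle1+2\tau(p),-3\rangle+(t_2,0),$$
where $t_i=s(p+e_i)-s(p)\in D_{i,\tau(p)}$. So the brick $z_i$ of $B_p$ is the mouth of a lock of $B_{p+e_i}$, and key $i$ fills this lock exactly. Distinct keys fill distinct locks. Fill each remaining lock with two copies of $F_2$. Every square is now covered exactly once.

### 3.4 From a tiling by $F_2,F_3,B$ to a Wang tiling

Fix an arbitrary tiling. We do not assume that its tiles are aligned with a common brick pattern.

**Lemma 5.** Suppose a tile of the tiling contains translates $Z$ and $Z+v$ of $U$, but not the notch of $Z+v$. Then this notch is covered by a copy of $B$. Moreover, $Z+v$ is either a piece of a pocket of that copy, or the mouth of one of its downward pockets.

*Proof.* Call a square of a tile *lone* if neither of its horizontal neighbours is in the tile. Call it a *hook* if, in addition, the square two steps below it is not in the tile. The notch of $Z+v$ must be a hook of the tile that covers it.

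The lone squares of a filler are its spikes, and these are not hooks. So the covering tile is a copy of $B$.

The indicator function of $B$ is a signed sum of indicators of translates of $U$. Core bricks and key pieces count positively, and pocket pieces negatively. All horizontal offsets are multiples of 5 squares, and spikes and notches lie in columns congruent to 2 modulo 5. So in each row, the indicator of $B$ takes the same value at columns $5i,\ 5i+1,\ 5i+3,\ 5i+4$. A lone square of $B$ is therefore the notch of a pocket piece, or the spike of a core brick or key piece.

Such a spike can be a hook only if a pocket has removed the square two steps below it. It then lies in that pocket's shaft or in the rectangle of its mouth. The only lone squares there are the notches of the pieces and, for a downward pocket, the notch of the mouth. ∎

In particular, **every filler touches a copy of $B$**, so the tiling contains a copy of $B$.

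**Lemma 6.** For each copy $Q$ of $B$ there are copies $\phi_1Q$ and $\phi_2Q$ whose displacements from $Q$ are
$$\langle\xi_1,1\rangle+(t_1,0)\quad\text{and}\quad\langle\xi_2,-3\rangle+(t_2,0),$$
where $\xi_i\in\{1,3\}$ and $t_i\in D_{i,(\xi_i-1)/2}$.

*Proof.* The horizontal neighbours of the bricks $z_1,z_2$ of $Q$ belong to $Q$. By (S), neither $z_1$ nor $z_2$ is a pocket piece of another copy.

Apply Lemma 5 with $Z=z_1$. If the resulting pocket were downward, $z_1$ would be one of its pieces or the translate just beyond its end. Both are impossible. So the pocket is upward, and $z_1$ is its mouth.

Apply Lemma 5 with $Z+v=z_2$. Since $z_2$ is not a piece, it is the mouth of a downward pocket.

A key has four pieces, so by (S) neither pocket has depth 2. Both are therefore locks. Let $\phi_iQ$ be the copy whose lock holds key $i$. The positions of the lock mouths give the stated displacements. ∎

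**Lemma 7.** For each copy $Q$ of $B$, with the notation of Lemma 6:

1. $\phi_1\phi_2Q=\phi_2\phi_1Q$;
2. $\xi_1=\xi_2$, so that we may define $\tau(Q)=(\xi_1-1)/2$;
3. $\tau(\phi_iQ)=1-\tau(Q)$ for $i=1,2$;
4. $t_1-t_2\equiv\tau(Q)\pmod2$.

*Proof.* Place $Q$ at the origin and write $Q_i=\phi_iQ$. We name positions by their coarse coordinates $\langle X,Y\rangle$, ignoring horizontal errors of at most $2\mu$. Distinct copies cannot have lenses with the same coarse centre, because their middle courses would overlap.

*Step 1: commutation.* Each of $\phi_2Q_1$ and $\phi_1Q_2$ lies at some $\langle n,-2\rangle$ with $n\in\{2,4,6\}$. The value $n=2$ would put its lens $b$ on lens $d$ of $Q$. For $n=4$ and for $n=6$, the copy has a lens at $\langle6,-2\rangle$. So the two copies coincide, which proves statement 1. Call this copy $Q_{12}$.

The pair $(\xi_1,\xi_2)=(1,3)$ is impossible, since both $Q_1$ and $Q_2$ would have a lens at $\langle3,-1\rangle$. As $n-\xi_i\in\{1,3\}$, four cases remain. In each we mark a point $o$.

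| $(\xi_1,\xi_2,n)$ | $o$ | situation among $Q,Q_1,Q_2,Q_{12}$ |
|---|---|---|
| $(3,1,4)$ | $\langle3,-1\rangle$ | no lens is centred at $o$ |
| $(3,3,6)$ | $\langle4,0\rangle$ | no lens is centred at $o$ |
| $(1,1,4)$ | $\langle3,-2\rangle$ | open gate, below $d$ of $Q_1$ and above $c$ of $Q_2$ |
| $(3,3,4)$ | $\langle3,0\rangle$ | open gate, below $b$ of $Q_1$ and above $a$ of $Q_2$ |

*Step 2: no other copy of $B$ comes near $o$.* Consider the cyclic sequence of lens centres
$$\langle2,0\rangle,\ \langle3,1\rangle,\ \langle\xi_1+2,1\rangle,\ \langle\xi_1+2,-1\rangle,\ \langle\xi_1+3,-2\rangle,$$
$$\langle\xi_2+3,-2\rangle,\ \langle\xi_2+2,-3\rangle,\ \langle3,-3\rangle,\ \langle2,-2\rangle.$$
These lenses belong, in order, to $Q$, to $Q_1$ (three entries), to $Q_{12}$ (two), to $Q_2$ (two), and to $Q$. Consecutive entries are equal, joined by a bridge or neck, or diagonal neighbours joined by a key.

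We join consecutive centres by paths of intact bricks of the four copies. For a bridge or neck, use the straight path in brick coordinates. For diagonal neighbours, follow the middle course of the left lens to its position $A/2+10\mu$. Then cross 33 courses at that position, and follow the middle course of the right lens.

The crossing lies in the courses $|y|\le16$ of the two lenses, where both have half-width at least $A/2+40\mu$. It misses all pockets. Indeed, step mouths have $|x|\le A/2-30\mu$, lock mouths have $|x+A/2|\le\mu$, and in the right lens the crossing is within $\mu$ of $-A/2+10\mu$.

We obtain a closed loop inside the four copies. In each row of the table, the listed coordinates show that it winds once around $o$. It also stays outside the neighbourhood $\mathcal N$ of $o$ that extends 20 positions and 10 courses in each direction.

Another copy of $B$ meeting $\mathcal N$ would be enclosed by the loop, since it is connected and disjoint from the loop. But the loop occupies 133 courses and $B$ occupies 197. So no other copy meets $\mathcal N$.

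*Step 3: the first two cases are impossible.* In these cases the four copies also miss $\mathcal N$. Then $o$ is covered by a filler that touches no copy of $B$, contrary to Lemma 5.

Hence $\xi_1=\xi_2$ and $n=4$. As this holds for every copy $Q$, statements 2 and 3 follow.

*Step 4: parity.* In the course of $o$, the lens above has mouths at the positions $x\equiv t_1\pmod 2$. The lens below has them at $x\equiv t_2+1-\tau(Q)\pmod 2$. If statement 4 fails, these parities agree. Then some brick $z$ at or next to $o$ is a mouth of neither lens.

The spike of $z$ lies in no copy of $B$, so it lies in a filler. Its left, right and upper neighbours belong to $Q_1$. It is therefore the topmost spike of that filler, and the filler contains $z$ and $z-v$. But $z-v\subset Q_2$, because $Q_2$ has no pocket at $z$. This contradiction proves statement 4. ∎

**Proof of Theorem 1.** Section 3.3 shows that $\{F_2,F_3,B\}$ tiles the plane if $W$ does.

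Conversely, take a tiling by $\{F_2,F_3,B\}$. By Lemmas 5 and 7 it contains a copy $Q$ of $B$ with $\tau(Q)=0$. For $p\in\mathbb N^2$, put $Q_p=\phi_1^{p_1}\phi_2^{p_2}Q$. By Lemma 7, $\phi_iQ_p=Q_{p+e_i}$ and $\tau(Q_p)=\tau(p)$.

Write the displacement of $Q_p$ from $Q$ in the form (4). This defines $s:\mathbb N^2\to\mathbb Z$. Lemma 6 gives condition (1), and statement 4 of Lemma 7 gives condition (2). By Lemma 3(b), $W$ tiles the plane. ∎

## 4. Two tiles

We identify $T=\{0,1,2,5,6,7\}$ with $T\times\{0\}$. It cannot tile the plane alone, because its gap of length 2 cannot hold a run of length 3. Nevertheless, it can fill gaps of variable length between suitably shaped ends.

Fix $\nu$ and $E_u$ from Lemma 4.

### 4.1 A sliding joint

In $\mathbb Z/18$ one can pass from the empty set to the whole group in nine moves. Move $j$ either adds a translate $T+r_j$ disjoint from the current set ($\epsilon_j=+1$), or removes one contained in it ($\epsilon_j=-1$).

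| $j$ | $\epsilon_j$ | $r_j$ | set after the move |
|---|---|---|---|
| 1 | $+$ | 0 | 0, 1, 2, 5, 6, 7 |
| 2 | $+$ | 10 | 0, 1, 2, 5, 6, 7, 10, 11, 12, 15, 16, 17 |
| 3 | $-$ | 5 | 0, 1, 2, 15, 16, 17 |
| 4 | $+$ | 6 | 0, 1, 2, 6, 7, 8, 11, 12, 13, 15, 16, 17 |
| 5 | $-$ | 11 | 1, 2, 6, 7, 8, 15 |
| 6 | $+$ | 16 | 0, 1, 2, 3, 4, 5, 6, 7, 8, 15, 16, 17 |
| 7 | $-$ | 17 | 2, 3, 7, 8, 15, 16 |
| 8 | $+$ | 12 | 0, 1, 2, 3, 7, 8, 12, 13, 14, 15, 16, 17 |
| 9 | $+$ | 4 | all of $\mathbb Z/18$ |

Define functions on $\mathbb Z$ by $H_j=\sum_{k\ge0}\mathbf 1_{T+r_j+18k}$ and
$$f(x)=\sum_{j=1}^9\epsilon_jH_j\big(x-(4j+\epsilon_j)\nu\big),\qquad g(x)=\sum_{j=1}^9\epsilon_jH_j\big(x-(4j-\epsilon_j)\nu\big).$$

The function $H_j$ vanishes for $x<0$. It is bounded above by the indicator of $T+r_j+18\mathbb Z$, and equals it for $x\ge18$. In each of $f$ and $g$, the nine starting points are increasing multiples of 18, at least $2\nu$ apart.

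So at any $x$, each sum equals the value at $x\bmod18$ of the indicator of a set in the table, or of the empty set. Hence $f$ and $g$ take values in $\{0,1\}$, vanish for $x\le0$, and equal 1 for $x\ge38\nu$.

Put $N=50\nu$. Then $f(x)-g(x-N)$ is the indicator of a set $R$ with
$$[38\nu,50\nu]\cap\mathbb Z\ \subset\ R\ \subset\ [0,88\nu].$$

**Lemma 8.** Let $s_i\in18\mathbb Z\cap[0,\nu]$ for $i\in\mathbb Z$. The sets $R+iN+s_i$ are pairwise disjoint, and the rest of $\mathbb Z$ is a disjoint union of translates of $T$.

*Proof.* Put $G_i(x)=g(x-iN-s_{i-1})-f(x-iN-s_i)$. Pair the $j$-th terms of $g$ and $f$. Their starting points differ by a multiple of 18. If $\epsilon_j=1$ the term of $g$ starts earlier, and if $\epsilon_j=-1$ the term of $f$ starts earlier. In both cases the pair contributes a finite sum of indicators of translates of $T$, with positive signs. So $G_i$ is such a sum.

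By telescoping,
$$\sum_i\big(\mathbf 1_{R+iN+s_i}(x)+G_i(x)\big)=\sum_i\big(g(x-iN-s_{i-1})-g(x-(i+1)N-s_i)\big)=1.$$
Thus every integer is covered exactly once. ∎

### 4.2 The tile $C$

We now use ordinary square coordinates. Enumerate $V=\{u^1,\dots,u^{24}\}$, and write $Lp=(Np_1,\,800p_2)$. For $1\le i\le24$, put
$$K_i=\big(T\times\{0,\,i+2\}\big)\cup\big((T+3)\times\{-1,1\}\big),\qquad w_i=(44\nu,\,30i).$$
The set $K_i$ consists of four disjoint translates of $T$. It contains every edge-neighbour of the domino $\{(3,0),(4,0)\}$, but not the domino itself. We call this domino its *eye*.

Start with the *body* $R\times\{0,\dots,799\}$. For each $i$:

- remove the *locks* $K_i+w_i-(t,0)$, for $t\in E_{u^i}$;
- add the *key* $K_i+w_i+Lu^i$.

The result is $C$. The locks lie well inside the solid rectangle $[38\nu,50\nu]\times[0,799]$. Locks with the same index are offset by at least 180, and locks with different indices occupy separated ranges of rows. The keys lie outside the body and are disjoint from one another.

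The only edge-connected components of $C$ with fewer than three squares are the eyes of the locks. Indeed, keys consist of horizontal runs of length 3. Body squares outside the solid rectangle lie in columns of height 800. Inside the rectangle, every remaining square outside an eye lies in, or is vertically adjacent to, a horizontal run of length at least 3.

### 4.3 Proof of Theorem 2

Suppose $W$ tiles the plane, and take $s$ with values in $180\mathbb Z\cap[0,\nu]$ from Lemma 4. Place a copy $C_p$ at $Lp+(s(p),0)$ for each $p\in\mathbb Z^2$.

By Lemma 8, applied in each row, the bodies are disjoint and their complement is tiled by $T$. By (3), key $i$ of $C_p$ exactly fills a lock of index $i$ in $C_{p+u^i}$. Distinct keys use distinct locks. Fill every unused lock with four copies of $T$. This gives a tiling.

Conversely, take any tiling by $T$ and $C$. It contains a copy $Q$ of $C$, since $T$ does not tile alone.

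The eye of key $i$ of $Q$ is surrounded by $Q$. Any tile meeting it therefore has a component contained in it. So this eye coincides with the eye of a lock in another copy of $C$. That lock has index $i$, since otherwise row $i+2$ of the key would overlap the other copy.

Thus for each copy $Q$ and each $u\in V$, there is a copy $\phi_uQ$ displaced from $Q$ by $Lu+(t,0)$ for some $t\in E_u$.

Two copies displaced by $(t,0)$ with $|t|\le3\nu$ overlap in the bottom row of their bodies, so they are equal. Letting $\phi_0$ be the identity, we get
$$\phi_u\phi_{u'}=\phi_{u+u'}\qquad\text{whenever }u,\ u',\ u+u'\in V\cup\{0\}.$$
Hence $\phi_{e_1}$ and $\phi_{e_2}$ are commuting bijections of the set of copies, and $\phi_u=\phi_{e_1}^{u_1}\phi_{e_2}^{u_2}$ for all $u\in V$.

Fix a copy $Q$, and write the displacement of $\phi_{e_1}^{p_1}\phi_{e_2}^{p_2}Q$ from $Q$ as $Lp+(s(p),0)$. Then $s$ satisfies (3), so $W$ tiles the plane by Lemma 4. Since $C$ is computable from $W$, the theorem follows. ∎
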